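\documentclass[a4paper,UKenglish,cleveref]{lipics-v2019}
\usepackage{amsmath,amssymb}
\usepackage[linesnumbered,lined,boxed]{algorithm2e}

\newcommand{\A}{\mathcal{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Img}{\Im}

\title{Unions of unambiguous automata and finite ambiguity:\\ exponential lower bounds}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Unions of unambiguous automata and finite ambiguity}
\authorrunning{Claude}
\Copyright{Claude}
\nolinenumbers

\begin{document}
\maketitle

\begin{abstract}
We show that the union of two unambiguous automata with $n$ states may need $2^{n^{1/12-o(1)}}$ states to be recognised unambiguously. The previous lower bound, due to G\"o\"os, Kiefer and Yuan, was quasipolynomial, and they left open whether it could be raised. The same bound holds for separating two disjoint regular languages by an unambiguous automaton, and for lowering the ambiguity of an automaton from $k+1$ to $k$, for every fixed $k$. The witness languages are explicit and binary. The proof resembles the generic learning algorithm of Colcombet, Petri\c{s}an and Stabile: a table is refined until its image stabilises, a chain argument bounds the number of refinements, and the stable tables are glued. Here the gluing produces a word with too many accepting runs.
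\end{abstract}

\section{Introduction}
\label{sec:intro}

The number of accepting runs is one of the oldest measures of nondeterminism. A nondeterministic finite automaton (NFA) is \emph{$k$-ambiguous} if no word has more than $k$ accepting runs, and \emph{unambiguous} (a UFA) if $k=1$. Such automata can be exponentially smaller than deterministic ones, yet for fixed $k$ their equivalence is decidable in polynomial time~\cite{SH85}. A survey can be found in~\cite{Col15}.

Two UFAs placed side by side form a $2$-ambiguous automaton for the union of their languages. It is natural to ask how many states it costs to remove the second run. G\"o\"os, Kiefer and Yuan~\cite{GKY22} proved a lower bound of $n^{\tilde\Omega(\log n)}$. They also proved a lower bound of $n^{\Omega(\log n)}$ for separating two disjoint NFA languages by a UFA. In both cases the known upper bounds are exponential, and they left the gap as an open problem.

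\paragraph*{Two runs from one word}

We first sketch why a second run can be unavoidable. Let $W$ be the set of words of some fixed length, and let $F,G\subseteq W$ be disjoint. Consider an automaton that accepts every word of $FW\cup WF$ and no word of $GG$. Suppose that it cannot tell a certain word $x\in W$ from the words of $F$, nor from those of $G$. By this we mean that whenever $x$ connects a few given pairs of states, some word of $F$ connects all these pairs, and so does some word of $G$.

Take $y,z\in F$ and accepting runs on $yx$ and on $xz$. These runs are in different states half-way. Otherwise $xx$ would be accepted, and then so would a word of $GG$. We would like both runs to read the same word. The second run reads $x$ in its first half, so it can read some $y'\in F$ instead. But the first run must now be replaced by a run on $y'x$, possibly with another middle state. This forces a change of $z$, hence of the second run, and the repairs could go on forever.

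The remedy is to consider all candidates for the first run at once. We impose requirements on the first half of the word for as long as one of them eliminates half of the candidates. This stops after logarithmically many steps. We treat the second run in the same way. Two surviving candidates picked at random then fit together with positive probability.

\paragraph*{Contributions}

Our main result says that a small automaton for a union of $m$ UFAs may be unable to save even one of the $m$ runs. All logarithms written $\log$ are binary.

\begin{theorem}
\label{thm:main}
There is $\varepsilon>0$ such that the following holds for all sufficiently large $n$ and all $2\le m\le n^{1/13}$. There are UFAs $\mathcal U_1,\dots,\mathcal U_m,\mathcal V$ over $\{0,1\}$, with at most $n$ states altogether, such that $L=L(\mathcal U_1)\cup\dots\cup L(\mathcal U_m)$ is disjoint from $L(\mathcal V)$, and every $(m-1)$-ambiguous automaton that accepts all words of $L$ and no word of $L(\mathcal V)$ has at least
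\[
2^{\,\varepsilon\, n^{1/12}\, m^{-13/12}\,(\log n)^{-1/3}}
\]
states.
\end{theorem}

The disjoint sum of the $\mathcal U_i$ is $m$-ambiguous. Taking $m=2$ or $m=k+1$ therefore gives the next statement.

\begin{corollary}
\label{cor:main}
Fix $k\ge1$. In the worst case, each of the following tasks requires $2^{\Omega(n^{1/12}/(\log n)^{1/3})}$ states, already over a binary alphabet.
\begin{enumerate}
\item \emph{Union:} recognising the union of two $n$-state UFAs by a UFA.
\item \emph{Hierarchy:} turning an $n$-state $(k+1)$-ambiguous automaton into an equivalent $k$-ambiguous one.
\item \emph{Separation:} given two $n$-state NFAs with disjoint languages, finding a $k$-ambiguous automaton that accepts all of the first language and nothing of the second.
\end{enumerate}
\end{corollary}

Determinisation performs each task with $2^{O(n)}$ states. All three costs are thus $2^{n^{\Theta(1)}}$, which is the sense in which we call them exponential.

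The method has a parallel in automata learning. Colcombet, Petri\c{s}an and Stabile~\cite{CPS21} describe Angluin's algorithm~\cite{Ang87} in terms of an image $\Img_{Q,T}$ attached to a set $Q$ of prefixes and a set $T$ of tests. Their learner enlarges $Q$ or $T$ while this changes the image. A chain condition forces it to stop, and a stable table can be folded into an automaton. Our lower-bound proof has three similar steps.
\begin{itemize}
\item The rows of our tables are candidate pieces of runs. The image consists of the rows that are compatible with the current tests (\cref{def:table}).
\item Stability is approximate: no small set of further tests removes a $1/m$ share of the image. The chain of images then has length $O(m\log S)$ for an automaton with $S$ states (\cref{lem:termination}).
\item From $m$ stable tables we assemble $m$ runs on one word (\cref{lem:gluing}).
\end{itemize}
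We also need a word $x$ as in the sketch above. It is supplied by a combinatorial statement about a family of disjoint subcubes indexed by a finite plane (\cref{prop:dense}). No result of~\cite{CPS21} and no category theory is assumed.

\paragraph*{Related works}

Ravikumar and Ibarra~\cite{RI89} studied how succinctness depends on the growth of ambiguity with the input length. Leung~\cite{Leu98} separated exponential from polynomial ambiguity, and Hromkovi\v{c} and Schnitger~\cite{HS11} separated the polynomial degrees from one another. Leung~\cite{Leu05} also gave an exponential gap between UFAs and finitely ambiguous automata, but there the number of runs grows with the number of states. Rank arguments cannot give such a gap between constant levels, because the Hankel matrix of an $n$-state $k$-ambiguous automaton has rank $n^{O(k)}$, see~\cite{HSKKS02}.

Operations on UFAs were studied in~\cite{JJS18}, and an upper bound of $\mathrm{poly}(n)\,2^{n/2}$ for union follows from~\cite{IK22}. Colcombet~\cite{Col15} conjectured that UFAs can be complemented, and disjoint NFAs separated by UFAs, at polynomial cost. Raskin~\cite{Ras18} refuted the first conjecture, and G\"o\"os, Kiefer and Yuan refuted the second. Complementation is not our subject, and a lower bound for it does not by itself give one for union.

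The closest work is~\cite{GKY22}, from which we take the shape $FW\cup WF$ of the hard language. Its proofs cut the input in two and apply communication complexity. By a theorem of Yannakakis~\cite{Yan91}, every cut of a union of two UFAs has a deterministic protocol with $O(\log^2 n)$ bits. A single cut therefore cannot give more than $n^{O(\log n)}$. Our argument looks at all dyadic intervals of positions together. The separation bound of~\cite{GKY22} holds even for complementary languages, whereas ours does not. Vinall-Smeeth~\cite{VS24} carried the quasipolynomial bounds over to structured circuits. For recent work on unstructured circuits, see~\cite{vBP26} and its references.

Three further ideas are borrowed. Eliminating a fixed share of the candidates in each round goes back to~\cite{AUY83,Yan91}. Describing a set of words by the few literals that it forces is in the spirit of Razborov's approximation method~\cite{Raz85}. The use of many subcubes with sparse pairwise conflicts was suggested by the sink function of~\cite{CMS20}.

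\paragraph*{Structure of the paper}

\Cref{sec:witness} introduces the witness languages, over a large alphabet, and their generic words. \Cref{sec:stab} presents the stabilisation procedure and the lower bound. \Cref{sec:conclusion} lists what remains open. The proofs are in Appendices~\ref{app:witness} and~\ref{app:stab}, and Appendix~\ref{app:binary} passes to a binary alphabet.

\section{Witness languages}
\label{sec:witness}

Automata may have several initial states and have no $\varepsilon$-transitions. The \emph{density} of a set of words of a given length is its probability under the uniform distribution on the words of that length.

Fix a power of two $q=2^d$, let $\FF$ be the field with $q$ elements, and put
\[
c=\Bigl\lfloor \tfrac1{24}\sqrt{q/(d+1)}\Bigr\rfloor .
\]
We assume throughout that $q$ is large enough to have $c\ge d+2$ and $c\ge\frac1{25}\sqrt{q/(d+1)}$.

\subsection{Segments and lanes}

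Since $\FF$ has characteristic two, it splits into $q/2$ pairs $\{u,u+1\}$. The alphabet $\Gamma$ consists of the subsets of $\FF$ that contain exactly one element of each pair. A \emph{segment} is a word of $W=\Gamma^{2q}$. Its positions are named by the elements of $\FF\times\{0,1\}$, in some fixed order.

A \emph{literal} is a pair $(j,u)$ of a position $j$ and an element $u\in\FF$. A segment $w$ \emph{satisfies} it if $u\in w_j$. In a uniformly random segment, the choices between $(j,u)$ and $(j,u+1)$ are independent fair coins.

\begin{definition}
For $(a,b)\in\FF^2$, the \emph{lane} $\lambda_{a,b}$ is the set of the $2q$ literals
\[
\bigl((t,0),\ at+b\bigr)\quad\text{and}\quad\bigl((t,1),\ bt+a^2\bigr),\qquad t\in\FF .
\]
A segment \emph{follows} a lane if it satisfies all its literals. A set of segments \emph{misses} a lane if none of its elements follows it.
\end{definition}

\begin{lemma}
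\label{lem:lanes}
\begin{enumerate}
\item No segment follows two different lanes.
\item Every literal belongs to exactly $q$ lanes.
\item Two different literals belong together to at most two lanes.
\end{enumerate}
\end{lemma}

Split the $q^2$ lanes into two halves of equal size, in any fixed way. Let $F$ be the set of segments that follow a lane of the first half, and define $G$ likewise for the second half. These sets are disjoint. Each is recognised by a UFA with $O(q^3)$ states, which guesses the lane and counts positions. For $m\ge2$, our witness languages are
\[
L_m=\bigcup_{i=1}^m W^{i-1}\,F\,W^{m-i}\qquad\text{and}\qquad G^m .
\]

\begin{example}[the linear learner]
Identify a language with its characteristic series over $\mathbb Q$. Then $L_m=W^m-(W-F)^m$, so $L_m$ has a weighted automaton of dimension $O(mq^3)$. The algorithm of~\cite{CPS21}, run over vector spaces, returns an automaton of at most this dimension. The lower bound below is thus invisible to the Hankel rank.
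\end{example}

\subsection{Cells and generic segments}

\begin{definition}
Let $\A$ be an automaton over $\Gamma$. For states $s,s'$, the \emph{cell} $Z_{s,s'}$ is the set of segments that label a run from $s$ to $s'$.
\end{definition}

\begin{example}
The segments that violate one fixed literal form a cell of an automaton with $2q+1$ states. This cell has density $1/2$ and misses exactly the $q$ lanes that contain the literal.
\end{example}

The sets $F$ and $G$ have very small density. Nevertheless, a dense cell of a small automaton cannot avoid either of them.

\begin{proposition}
\label{prop:dense}
In an automaton over $\Gamma$ with at most $2^c$ states, every cell of density at least $2^{-c}$ misses fewer than $q^2/2$ lanes. In particular, it meets both $F$ and $G$.
\end{proposition}

The proof builds a run that follows a given lane by repeatedly halving the interval of positions. A dense set of words excludes only a few literals. If one literal of the lane is excluded somewhere, we choose the intermediate states again so as to accommodate it. The construction fails only if a second literal is then excluded, and two literals determine at most two lanes.

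\begin{definition}
A segment $x$ is \emph{$R$-generic} for $\A$ if, whenever at most $R$ cells of $\A$ all contain $x$, their intersection meets both $F$ and $G$. The intersection of no cells is $W$.
\end{definition}

\begin{lemma}
\label{lem:generic}
If $\A$ has $S$ states, $R\ge1$ and $S^{2R}\le 2^c$, then some segment is $R$-generic for~$\A$.
\end{lemma}

This lemma is all that the next section needs to know about $F$ and $G$.

\section{The stabilisation procedure}
\label{sec:stab}

Fix $m\ge 2$ and an automaton $\A$ over $\Gamma$, with $S$ states, that accepts all words of $L_m$ and no word of $G^m$. Every letter occurs in $L_m$, so a one-state automaton accepting $L_m$ accepts everything. Hence $S\ge2$. Put
\[
\ell=\lceil 2m\ln S\rceil\qquad\text{and}\qquad R=(m-1)\,\ell .
\]
Until \cref{thm:gamma}, we assume that an $R$-generic segment $x$ is given.

\subsection{Tables}

A \emph{skeleton} is a tuple of states $\kappa=(s_0,\dots,s_m)$ with $s_0$ initial and $s_m$ final. Its $i$-th \emph{side} is the cell $Z_i(\kappa)=Z_{s_{i-1},s_i}$. The skeleton \emph{carries} the words of $Z_1(\kappa)\cdots Z_m(\kappa)$. A word of $W^m$ is accepted if and only if some skeleton carries it. Different skeletons carrying a word give different accepting runs on it.

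\begin{definition}
A skeleton $\kappa$ has \emph{type} $i$ if $x\in Z_j(\kappa)$ for all $j\ne i$.
\end{definition}

\begin{lemma}
\label{lem:types}
No skeleton has two different types.
\end{lemma}

It therefore suffices to find one word that is carried by a skeleton of each type. On segment $i$, this word has to lie in the $i$-th side of the skeleton of type $i$. It also has to lie in $m-1$ further cells, which come from the other skeletons and all contain $x$. This suggests the following choice of rows and tests.

\begin{definition}
\label{def:table}
Let $Q_i=\{Z_i(\kappa):\kappa\text{ has type }i\}$; its elements are called \emph{rows}. A \emph{test} is a cell that contains $x$. For a set $T$ of tests, the \emph{image} of the table $(Q_i,T)$ is
\[
\Img_i(T)=\Bigl\{Z\in Q_i \;:\; Z\cap\bigcap_{Y\in T}Y\neq\emptyset\Bigr\}.
\]
The set $T$ is \emph{$i$-stable} if every set $T'$ of at most $m-1$ tests satisfies
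\[
|\Img_i(T\cup T')|>\Bigl(1-\frac1m\Bigr)\,|\Img_i(T)| .
\]
\end{definition}

Adding tests can only shrink the image. The strict inequality implies that the image of an $i$-stable set is nonempty. Genericity keeps the image from becoming empty too early.

\begin{lemma}
\label{lem:nonempty}
If $T$ consists of at most $R$ tests, then $\Img_i(T)\neq\emptyset$.
\end{lemma}

\subsection{The procedure and the lower bound}

Algorithm~\ref{alg:stab} stabilises the $m$ tables separately and then picks one row from each. It serves only as an existence proof, so its running time is irrelevant.

\begin{algorithm}[ht]
\caption{Finding $m$ accepting runs on one word}
\label{alg:stab}
\For{$i=1,\dots,m$}{
  $T_i:=\emptyset$\;
  \While{$T_i$ is not $i$-stable}{
    add to $T_i$ a set $T'$ of at most $m-1$ tests with $|\Img_i(T_i\cup T')|\le(1-1/m)\,|\Img_i(T_i)|$\;
  }
  for each row $Z\in\Img_i(T_i)$, fix a skeleton of type $i$ whose $i$-th side is $Z$\;
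  choose such a row uniformly at random, and let $\kappa_i$ be its skeleton\;
}
\Return{$\kappa_1,\dots,\kappa_m$}
\end{algorithm}

\begin{lemma}
\label{lem:termination}
For each $i$, the \textbf{while} loop stops after fewer than $\ell$ iterations.
\end{lemma}

\begin{lemma}
\label{lem:gluing}
With positive probability, some word is carried by all of $\kappa_1,\dots,\kappa_m$.
\end{lemma}

By \cref{lem:types} these skeletons are distinct, so that word has at least $m$ accepting runs. Together with \cref{lem:generic}, this yields the lower bound over $\Gamma$.

\begin{theorem}
\label{thm:gamma}
Let $m\ge2$. If an $(m-1)$-ambiguous automaton with $S$ states accepts all words of $L_m$ and no word of $G^m$, then
\[
\log S>\frac1{10m}\Bigl(\frac{q}{d+1}\Bigr)^{1/4}.
\]
\end{theorem}

\Cref{thm:main} follows by coding each letter of $\Gamma$ as the list of its elements. This costs a factor $O(\log q)$ in the size of the witness automata.

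\section{Conclusion and future work}
\label{sec:conclusion}

We have shown that union and separation are exponentially expensive for unambiguous automata, and that each additional accepting run can save exponentially many states. The proof stabilises a table in the manner of a learning algorithm, and reads off accepting runs where a learner would read off a hypothesis.

Two questions remain. First, the exponent $1/12$ is far from the exponent $1$ of the upper bounds. Our argument loses a square because it intersects about $\log S$ cells of an automaton with $S$ states. Second, the two languages in our separation result are disjoint but not complementary. We do not know whether a language can require exponentially large UFAs when both it and its complement have small NFAs.

\appendix

\section{Proofs for Section~\ref{sec:witness}}
\label{app:witness}

\begin{proof}[Proof of \cref{lem:lanes}]
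(1) Let $(a,b)\ne(a',b')$. If $a\ne a'$, take $t=(1+b+b')/(a+a')$. At position $(t,0)$, the values of the two lanes differ by $(a+a')t+b+b'=1$. If $a=a'$, take $t=1/(b+b')$. At position $(t,1)$, they differ by $(b+b')t=1$. No letter contains both $u$ and $u+1$.

(2) The equation $at+b=u$ has one solution $b$ for each $a$. The equation $bt+a^2=u$ has one solution $a$ for each $b$, because squaring is a bijection of $\FF$.

(3) Different literals at the same position have no lane in common. Literals at $(t,0)$ and $(t',0)$, with $t\neq t'$, determine $a$ and then $b$. Literals at $(t,1)$ and $(t',1)$ determine $b$ and then $a$. Finally, $at+b=u$ and $bt'+a^2=u'$ imply $a^2+tt'a+ut'+u'=0$. This leaves at most two values of $a$, and $a$ determines $b$.
\end{proof}

\begin{proof}[Proof of \cref{prop:dense}]
Let $Z=Z_{s_0,s_1}$ be the given cell, and put $h=3c+d+2\le 4c$. Halving the interval of all $2q=2^{d+1}$ positions repeatedly gives $4q-1$ \emph{dyadic} intervals. A \emph{piece} is a triple $\alpha=(I,s,s')$ of a dyadic interval and two states. There are fewer than $2^{2c+d+2}$ pieces. The \emph{root} $\rho$ is the piece formed by the full interval, $s_0$ and $s_1$.

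\medskip\noindent\textbf{Step 1: discarding sparse pieces.}
For $\alpha=(I,s,s')$ we define sets $K(\alpha)\subseteq K^\circ(\alpha)\subseteq\Gamma^I$ by induction on $|I|$. If $|I|=1$, then $K^\circ(\alpha)$ is the set of letters that label a transition from $s$ to $s'$. If $I$ has halves $I_1,I_2$, then
\[
K^\circ(\alpha)=\bigcup_{r}K(I_1,s,r)\,K(I_2,r,s'),
\]
where $r$ ranges over all states. In both cases, $K(\alpha)=K^\circ(\alpha)$ if this set has density at least $2^{-h}$, and $K(\alpha)=\emptyset$ otherwise. Every word of $K(\alpha)$ labels a run from $s$ to $s'$. Call $\alpha$ \emph{live} if $K(\alpha)\ne\emptyset$.

We claim that $\rho$ is live. Let $w\in Z\setminus K(\rho)$, and fix a run on $w$ from $s_0$ to $s_1$. The states of this run at the two ends of a dyadic interval $I$ define a piece $\alpha_I$. Choose $I$ minimal such that $w|_I\notin K(\alpha_I)$. Then $w|_I\in K^\circ(\alpha_I)$, and hence $K^\circ(\alpha_I)$ has density less than $2^{-h}$. By a union bound over all pieces, $Z\setminus K(\rho)$ has density less than $2^{2c+d+2-h}=2^{-c}$. Since $Z$ has density at least $2^{-c}$, the claim follows.

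\medskip\noindent\textbf{Step 2: excluded literals.}
For a live piece $\alpha=(I,s,s')$, let $H(\alpha)$ be the set of literals with position in $I$ that no word of $K(\alpha)$ satisfies. As $K(\alpha)$ is nonempty, $H(\alpha)$ never contains both $(j,u)$ and $(j,u+1)$. Its elements thus fix distinct independent coins, so $K(\alpha)$ has density at most $2^{-|H(\alpha)|}$. Hence
\[
|H(\alpha)|\le h .
\]

\medskip\noindent\textbf{Step 3: trees.}
A \emph{tree for} $\alpha$ is a binary tree of live pieces with root $\alpha$, subject to two conditions. A node $(I,s,s')$ with $|I|>1$ has children $(I_1,s,r)$ and $(I_2,r,s')$ for some state $r$. The nodes with $|I|=1$ are the leaves. If $\alpha=(I,s,s')$, such a tree has $2|I|-1$ nodes. Choosing a letter of $K(\beta)$ at each leaf $\beta$ gives a word that labels a run from $s$ to $s'$.

Let $\alpha=(I,s,s')$ be live with $|I|>1$, and let $\sigma\notin H(\alpha)$ be a literal. Pick a word of $K(\alpha)$, and require that it satisfy $\sigma$ if the position of $\sigma$ lies in $I$. This word belongs to $K(\alpha_1)K(\alpha_2)$, where $\alpha_1=(I_1,s,r)$ and $\alpha_2=(I_2,r,s')$ for some $r$. So $\alpha_1$ and $\alpha_2$ are live, and $\sigma\notin H(\alpha_1)\cup H(\alpha_2)$.

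By iteration, for each live $\alpha$ and each $\sigma\notin H(\alpha)$ we obtain a tree $\mathcal T(\alpha,\sigma)$ for $\alpha$ such that $\sigma\notin H(\beta)$ for all its nodes $\beta$. We fix these trees. The same construction without $\sigma$ gives a tree $\mathcal T$ for $\rho$, which we also fix.

\medskip\noindent\textbf{Step 4: counting bad lanes.}
Call a pair of literals $(\sigma,\tau)$ \emph{critical} if there is an inner node $\alpha$ of $\mathcal T$ such that
\begin{itemize}
\item $\sigma\in H(\alpha')\setminus H(\alpha)$ for a child $\alpha'$ of $\alpha$ in $\mathcal T$, and
\item $\tau\in H(\beta)$ for a node $\beta$ of $\mathcal T(\alpha,\sigma)$.
\end{itemize}
By the choice of $\mathcal T(\alpha,\sigma)$, we then have $\sigma\ne\tau$.

An inner node with interval $I$ gives at most $2h$ choices of $\sigma$, and for each of them at most $2|I|h$ choices of $\tau$. The inner nodes of $\mathcal T$ lie on $d+1$ levels, and the lengths of the intervals on each level add up to $2q$. There are therefore at most $8q(d+1)h^2$ critical pairs.

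Call a lane \emph{bad} if it meets $H(\rho)$ or contains both literals of a critical pair. By \cref{lem:lanes}, the number of bad lanes is at most
\[
qh+16q(d+1)h^2\;\le\;17q(d+1)(4c)^2\;\le\;\frac{272}{576}\,q^2\;<\;\frac{q^2}{2}.
\]

\medskip\noindent\textbf{Step 5: the other lanes are not missed.}
Let $\lambda$ be a lane that is not bad. We prove the following by induction on $|I|$. If $\alpha=(I,s,s')$ is a node of $\mathcal T$ with $\lambda\cap H(\alpha)=\emptyset$, then some word of $\Gamma^I$ labels a run from $s$ to $s'$ and satisfies all literals of $\lambda$ with position in $I$.

If $|I|=1$, this is the definition of $H(\alpha)$. Let $|I|>1$. If $\lambda\cap H(\alpha')=\emptyset$ for both children $\alpha'$, we concatenate the two words given by induction. Otherwise there is a child $\alpha'$ and a literal $\sigma\in\lambda\cap H(\alpha')$, and $\sigma\notin H(\alpha)$ by assumption. As $\lambda$ contains no critical pair, it is disjoint from $H(\beta)$ for every node $\beta$ of $\mathcal T(\alpha,\sigma)$. At each leaf $\beta$ of that tree we can thus choose a letter of $K(\beta)$ that satisfies the literal of $\lambda$ at this position. These letters form the required word.

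Applied to $\rho$, this gives a segment of $Z$ that follows $\lambda$. So $Z$ misses only bad lanes, and it cannot miss a whole half of the lanes.
\end{proof}

\begin{proof}[Proof of \cref{lem:generic}]
There are at most $S^{2R}$ tuples of $R$ cells. Consider those whose intersection has density less than $2^{-c}$. The union of these intersections has density less than $S^{2R}2^{-c}\le1$, so some segment $x$ lies outside it.

Take between $1$ and $R$ cells that contain $x$, and repeat some of them to obtain exactly $R$. Their intersection has density at least $2^{-c}$, by the choice of $x$. It is a cell of the $R$-fold product of $\A$ with itself, which has $S^R\le2^c$ states. By \cref{prop:dense}, it meets $F$ and $G$. The empty intersection $W$ meets them as well.
\end{proof}

\section{Termination and correctness of the procedure}
\label{app:stab}

\begin{proof}[Proof of \cref{lem:types}]
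A skeleton of two different types contains $x$ in all its sides. Since $x$ is $R$-generic and $R\ge1$, each side meets $G$. The skeleton then carries a word of $G^m$, but $\A$ accepts no such word.
\end{proof}

\begin{proof}[Proof of \cref{lem:nonempty}]
By genericity, some $y\in F$ lies in all tests of $T$. The word $x^{i-1}y\,x^{m-i}$ belongs to $L_m$, so a skeleton $\kappa$ carries it. This skeleton has type $i$, and $y\in Z_i(\kappa)$. Hence $Z_i(\kappa)\in\Img_i(T)$.
\end{proof}

\begin{proof}[Proof of \cref{lem:termination}]
Suppose that the body of the loop has been executed $\ell$ times. Then $|T_i|\le(m-1)\ell=R$, so $\Img_i(T_i)$ is nonempty by \cref{lem:nonempty}. On the other hand, there are at most $S^2$ cells, and so
\[
|\Img_i(T_i)|\le S^2\Bigl(1-\frac1m\Bigr)^{\ell}<S^2\exp(-\ell/m)\le 1 .
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of \cref{lem:gluing}]
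For each $i$, let $T'_i=\{Z_i(\kappa_j): j\ne i\}$. The skeleton $\kappa_j$ has type $j\neq i$, so its $i$-th side contains $x$. Thus $T'_i$ is a set of at most $m-1$ tests.

The set $T'_i$ depends only on the random choices with index $j\ne i$. Conditionally on these choices, $Z_i(\kappa_i)$ is uniform in $\Img_i(T_i)$. Since $T_i$ is $i$-stable and $\Img_i(T_i\cup T_i')\subseteq\Img_i(T_i)$,
\[
\Pr\bigl[\,Z_i(\kappa_i)\notin\Img_i(T_i\cup T'_i)\,\bigr]<\frac1m .
\]
With positive probability, none of these $m$ events occurs. In that case, for every $i$ there is a segment $y_i$ that lies in $Z_i(\kappa_i)$ and in every test of $T_i'$. In other words, $y_i\in Z_i(\kappa_j)$ for all $j$. The word $y_1\cdots y_m$ is carried by every $\kappa_j$.
\end{proof}

\begin{proof}[Proof of \cref{thm:gamma}]
Suppose that the inequality fails. Since $c\ge\frac1{25}\sqrt{q/(d+1)}$, we get $\log S\le\sqrt c/(2m)$. As $m,S\ge2$, we have $\ell\le 2m\ln S+1\le 2m\log S$, and hence $R\le 2m^2\log S$. It follows that
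\[
S^{2R}\le 2^{4m^2(\log S)^2}\le 2^c .
\]
By \cref{lem:generic}, there is an $R$-generic segment. By \cref{lem:termination,lem:gluing}, some word is carried by skeletons of types $1,\dots,m$. These are distinct by \cref{lem:types}, so the word has at least $m$ accepting runs. This contradicts $(m-1)$-ambiguity.
\end{proof}

\section{The binary alphabet}
\label{app:binary}

\begin{proof}[Proof of \cref{thm:main}]
Write the elements of $\FF$ in a basis over $\FF_2$ whose last vector is $1$. This gives each $u$ a name $\langle u\rangle\in\{0,1\}^d$, and the names of $u$ and $u+1$ differ only in their last bit.

A \emph{list} is a binary word $0\langle u_1\rangle\cdots0\langle u_p\rangle\,1$ with $p\ge0$. Lists form a prefix code, so a binary word has at most one factorisation into lists. A list \emph{confirms} $u$ if $u$ is among its items and $u+1$ is not. The lists that confirm a given $u$ are recognised by a deterministic automaton with $O(d)$ states. It stores its position in the current item, whether this item agrees with $\langle u\rangle$ so far, and whether $u$ has been seen. The set of all lists also needs only $O(d)$ states.

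\medskip\noindent\textbf{The witness automata.}
Let $\widehat W$ be the set of concatenations of $2q$ lists, one for each position. Such a word \emph{follows} a lane if, for every literal $(j,u)$ of the lane, its list at position $j$ confirms $u$. No list confirms both $u$ and $u+1$. So, by the proof of \cref{lem:lanes}(1), a word follows at most one lane. Define $\widehat F$ and $\widehat G$ from the two halves of the lanes, as before. They are disjoint, and each has a UFA with $O(q^3d)$ states. The set $\widehat W$ has a deterministic automaton with $O(qd)$ states.

By unique factorisation, the usual concatenation of these automata is unambiguous. We obtain UFAs $\mathcal U_i$ for $\widehat W^{i-1}\widehat F\,\widehat W^{m-i}$ and a UFA $\mathcal V$ for $\widehat G^m$. The language of $\mathcal V$ is disjoint from that of each $\mathcal U_i$. For $m\le q$, these automata have at most $Cmq^3d$ states altogether, where $C$ is an absolute constant.

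\medskip\noindent\textbf{The lower bound.}
Code a letter $\gamma\in\Gamma$ by the list of its elements in a fixed order. This list confirms $u$ if and only if $u\in\gamma$. The codes of the words of $L_m$ therefore lie in $L=\bigcup_iL(\mathcal U_i)$, and those of the words of $G^m$ lie in $L(\mathcal V)$.

Let $\widehat\A$ be an $(m-1)$-ambiguous automaton that accepts all words of $L$ and no word of $L(\mathcal V)$. Define $\A$ over $\Gamma$ with the same states, initial states and final states. It has a transition from $s$ to $s'$ on $\gamma$ whenever $\widehat\A$ has a run from $s$ to $s'$ on the code of $\gamma$. Then $\A$ accepts a word exactly when $\widehat\A$ accepts its code. Different accepting runs of $\A$ on a word extend to different accepting runs of $\widehat\A$ on its code. So $\A$ is $(m-1)$-ambiguous, and \cref{thm:gamma} applies to it.

\medskip\noindent\textbf{The parameters.}
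Given $n$ and $2\le m\le n^{1/13}$, let $q=2^d$ be the largest power of two with $Cmq^3d\le n$. Then $d\le\log n$ and
\[
q=\Omega\Bigl(\bigl(n/(m\log n)\bigr)^{1/3}\Bigr).
\]
For large $n$, this gives $q\ge m$, and $q$ satisfies the standing assumptions of \cref{sec:witness}. By \cref{thm:gamma}, the logarithm of the number of states of $\widehat\A$ exceeds
\[
\frac1{10m}\Bigl(\frac q{d+1}\Bigr)^{1/4}=\Omega\Bigl(\frac{n^{1/12}}{m^{13/12}(\log n)^{1/3}}\Bigr),
\]
with an absolute implied constant.
\end{proof}

\end{document}
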